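\documentclass[12pt]{amsart}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}%
{-\baselineskip}{-0.5\baselineskip}{\normalfont\normalsize\bfseries}}
\makeatother

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Lb}{\Lambda}
\newcommand{\lb}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title[Foliation algebras with zero $K$-theory]{Foliation Algebras with Zero
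$K$-Theory and the Longitudinal Index Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth transversally oriented codimension one foliations of closed
manifolds whose reduced $C^*$-algebra has zero $K$-theory. They exist on every
closed orientable manifold of dimension at least seven which fibres over the
circle with connected fibre, and in particular on spin manifolds with nonzero
$\widehat A$-genus. Every longitudinal elliptic operator on such a foliation has
index zero. Consequently Connes' theorem on the transverse fundamental class, and
the $C^*$-algebraic form of his longitudinal index formula, are false if the
holonomy groupoid is allowed to be non-Hausdorff.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The higher index theorem of A.~Connes \cite{cn86, cn94} computes, by an integral of
characteristic classes, the pairing of the index of a longitudinal elliptic operator
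with a cohomology class of the classifying space of a foliation groupoid. For
equivariant fibrations A.~Gorokhovsky \cite{go05} obtained it from a calculation of
V.~Nistor's bivariant Chern character \cite{ni93}. These results concern smooth
convolution algebras. Their geometric applications depend on a further theorem of
Connes, by which the pairing extends, for suitable classes, to the $K$-theory of the
$C^*$-algebra of the foliation. We ask here whether this further step is possible for
every foliation. It is not, and the failure can be total: the $K$-theory of the
$C^*$-algebra can be zero.

The setting is as follows. Let $M$ be a closed connected manifold, $\cf$ a
transversally oriented foliation of class $C^\infty$, and $G$ its holonomy groupoid.
The manifold $G$ need not be Hausdorff; it is not for the Reeb foliation of $S^3$.
Connes' algebra $C^*_r(M,\cf)$ is defined in all cases \cite{cn82}. One takes the
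linear span of the functions which are continuous and compactly supported on Hausdorff
open subsets of $G$, and completes it using the regular representations on the
holonomy coverings of the leaves.

Two constructions produce classes in its $K$-theory. A longitudinal elliptic operator
$D$ has an index $\Ind D\in K_*(C^*_r(M,\cf))$, see \cite{cs84}. A small transverse
disc has a Bott element, which gives a class $\beta$ independent of the disc. It is the
image of a point under the Baum--Connes assembly map \cite{bc00}. Connes' theorem
\cite[Section 8]{cn86}, \cite[Section III.7]{cn94}, applied to the cohomology class
$1$, provides an additive map $\varphi:K_*(C^*_r(M,\cf))\to\Cb$, the transverse
fundamental class, with $\varphi(\beta)\neq0$. In codimension one, and with a suitable
normalization, it satisfies
\begin{equation}\label{formula}
\varphi(\Ind D_E)=\int_M\widehat A(\cf)\Ch(E)
\end{equation}
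for the Dirac operator along spin leaves twisted by a bundle $E$. In particular
$\beta$ has infinite order, and the $K$-theory of a foliation algebra is never a
torsion group. The theorem is often quoted with no separation hypothesis on $G$. We
show that it cannot hold in that generality.

\begin{thm}\label{mainthm}
Let $M$ be a closed orientable manifold of dimension at least $7$ which fibres over the
circle with connected fibre. Then $M$ carries a transversally oriented $C^\infty$
foliation $\cf$ of codimension one such that
\[
K_0\left(C^*_r(M,\cf)\right)=K_1\left(C^*_r(M,\cf)\right)=0 .
\]
If the fibre is simply connected, $\cf$ can be chosen so that its holonomy and
monodromy groupoids coincide.
\end{thm}

For these foliations the assembly map is identically zero, and so is the index of every
longitudinal elliptic operator. The last sentence of the theorem shows that passing to
the monodromy groupoid is no remedy. Multiplying by a torus foliated by points gives
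examples in every codimension.

To see what this means for \eqref{formula}, recall that B.~Hanke, T.~Schick and
W.~Steimle \cite[Theorem 1.4]{hss14} have constructed, in all large dimensions
divisible by four, closed spin manifolds with nonzero $\widehat A$-genus which fibre
over the circle with simply connected fibre. A transversally oriented codimension one
foliation of such a manifold has $TM\cong\cf\oplus\Rb$. Hence $\cf$ is spin and
$\widehat A(\cf)=\widehat A(TM)$, and Theorem \ref{mainthm} gives the following.

\begin{cor}\label{ahat}
There is a closed spin manifold with a smooth codimension one spin foliation such that
$\int_M\widehat A(\cf)\ne0$, while the longitudinal Dirac operator has index zero in
the $K$-theory of the reduced $C^*$-algebra, both of the holonomy groupoid and of the
monodromy groupoid. No map $\varphi$ satisfies \eqref{formula} for this foliation.
\end{cor}

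Connes' best known application of \eqref{formula} is that a spin foliation with leaves
of positive scalar curvature has $\widehat A(M)=0$. That statement remains true for all
foliations, by W.~Zhang's proof \cite{zh17}, which uses no groupoid; see also
\cite{sy25}. So the foliation of Corollary \ref{ahat} admits no leafwise metric of
positive scalar curvature, although its reduced algebra does not detect this.

The construction is local enough to be inserted into a given foliation.

\begin{thm}\label{local}
Let $\cf_0$ be a transversally oriented codimension one $C^\infty$ foliation of a closed
connected orientable manifold of dimension at least $7$. One can change $\cf_0$ inside
a tubular neighbourhood of a closed transversal so that the new foliation has
$\beta=0$.
\end{thm}

By Thurston's existence theorem \cite{th76}, the transverse fundamental class therefore
fails to exist for some foliation of each closed connected orientable manifold of
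dimension at least $7$ with zero Euler characteristic.

The proof of Theorem \ref{mainthm} goes like this. Our foliation has a compact leaf onto
which the leaves on both sides spiral. Its holonomy group is
\[
\G=(\Zb^2*\Zb^2)\rtimes\Zb .
\]
On one side $\G$ acts faithfully, and on the other it acts through $\Zb$. The subgroup
$\Zb^2*\Zb^2$ is not amenable, and its spectral gap splits the reduced algebra into a
direct sum, with one summand for each side. Each summand is Morita equivalent to a
crossed product of the functions on a \emph{closed} half-line. Since that algebra of
functions is contractible, both summands have zero $K$-theory. The main point is to find
a non-amenable group of germs, infinitely tangent to the identity, which is normalized
by a contraction and which can be realized on a closed manifold without creating any
further $K$-theory.

The use of a spectral gap at a non-separated point of a groupoid is not new. It goes
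back to G.~Skandalis (appendix to \cite{re91}), and N.~Higson, V.~Lafforgue and Skandalis
\cite{hls02} used it to disprove the Baum--Connes conjecture for foliations with
non-Hausdorff holonomy groupoid. Their paper is the closest earlier work. We claim no
novelty for the failure of that conjecture, and Theorem \ref{local} is a direct
development of their idea. What we add is the vanishing of the whole $K$-theory, on
prescribed manifolds, and its consequence for the index formula. Nothing similar can
happen for a discrete group, where the trace always detects the class of a point, even
though the reduced assembly map can fail to be injective \cite{oa26}. Two other
ingredients are borrowed. Actions of $\Zb^2\rtimes\Zb$ on the line in which $\Zb^2$ lies
in a flow are classical, compare \cite{pl83}, and Lemma \ref{generic} adapts a standard
genericity argument, compare \cite{gh01}.

Our results are negative ones, and we do not propose a corrected index theorem for
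non-Hausdorff groupoids. They do not affect the Hausdorff case, and they say nothing
about the maximal $C^*$-algebra or about the leafwise homotopy invariance of higher
signatures.

Section \ref{germs} produces the action of $\G$ on the line. In Section \ref{foliation}
we realize this action as the holonomy of a foliation. Section \ref{algebra} contains
the computation of the $C^*$-algebra and completes the proofs.

\section{Construction of the action of $\G$}\label{germs}

This section is one-dimensional. In \ref{interval} we let $\Zb^2*\Zb^2$ act on an
interval. In \ref{line} we repeat this action along a line with decaying amplitude, and
add a fixed point at infinity.

\subsection{}\label{interval}
Put
\[
A=\Zb^2,\qquad B=\begin{bmatrix}2&1\\1&1\end{bmatrix},\qquad
\lb=\frac{3-\sqrt5}{2}\in(0,1).
\]
Choose a nonzero homomorphism $\ell:A\to\Rb$ with $\ell(Bm)=\lb\,\ell(m)$. It is
injective, because $B$ has no rational eigenvector. Let $\Lb=A_1*A_2$ be the free product
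of two copies of $A$, and let $\phi$ be the automorphism of $\Lb$ which equals $B$ on each
factor. Define
\begin{equation}\label{gamma}
\G=\Lb\rtimes\langle t\rangle,\qquad t^{-1}wt=\phi(w)\quad\text{for }w\in\Lb .
\end{equation}

Let $\cd$ be the group of $C^\infty$ diffeomorphisms of $[0,1]$ which are infinitely
tangent to the identity at both endpoints. It is a Baire space in the $C^\infty$
topology. Fix a smooth vector field $X$ on $[0,1]$ which is positive on $(0,1)$ and
vanishes to infinite order at $0$ and $1$. We regard $A$ as a subgroup of $\cd$ by
$m\mapsto\exp(\ell(m)X)$. It acts freely on $(0,1)$.

\begin{lemma}\label{generic}
There is $g\in\cd$ with the following property. Put $X_1=X$ and $X_2=g_*X$, and let
$m\in A_i$ act on $[0,1]$ by $\exp(\ell(m)X_i)$. Then no nontrivial element of $\Lb$ acts
as the identity on a nonempty open interval.
\end{lemma}

\begin{proof}
The group $\Lb$ embeds in the abstract free product $A*\langle g\rangle$ as
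$A*gAg^{-1}$, so it is enough to prove the statement for $A*\langle g\rangle$. Write its
elements as reduced words whose letters are $g$, $g^{-1}$ and the nonzero elements of $A$.
For a nonempty reduced word $w$ and an interval $J\subset(0,1)$ with rational endpoints,
let $O(w,J)$ be the set of $g\in\cd$ for which $w$ is not the identity on $J$. This set is
open. By Baire's theorem it suffices to show that it is dense, which we do by induction
on the length of $w$.

If $w\in A$ there is nothing to prove. Otherwise number the letters of $w$ in the order
in which they act, and let the $m$-th letter $c$ be the last one equal to $g^{\pm1}$. By
the inductive hypothesis and Baire's theorem, for a dense set of $g$ every shorter
nonempty reduced word has a nowhere dense set of fixed points. Take such a $g$. For
$x\in J$ denote by $x_i$ the image of $x$ under the first $i$ letters. We can choose $x$ so
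that $x_0,\dots,x_{m-1}$ are distinct.

If $w(x)\ne x$, then $g\in O(w,J)$. If $w(x)=x$, replace $c$ by $c\circ\zeta$, where
$\zeta\in\cd$ is close to the identity, moves $x_{m-1}$, and is supported away from
$x_0,\dots,x_{m-2}$. The points $x_1,\dots,x_{m-1}$ do not change. Indeed, an earlier
occurrence of $c$ is applied to one of $x_0,\dots,x_{m-2}$. An earlier occurrence of
$c^{-1}$ has its value among $x_1,\dots,x_{m-2}$, since the $(m-1)$-th letter is not
$c^{-1}$. The point $x_m$ does change, and no later letter involves $g$. Hence after the
perturbation $w(x)\neq x$.
\end{proof}

We fix such a $g$ from now on.

\subsection{}\label{line}
Let $T_+$ be a copy of $\Rb$, with coordinate $u$. For $i=1,2$ define a vector field $Y_i$
on $T_+$ as follows: on $[k,k+1]$, $k\in\Zb$, it is the translate of $\lb^kX_i$. It is
smooth because $X_i$ is flat at the endpoints, and it is complete. Let $m\in A_i$ act on
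$T_+$ by $\exp(\ell(m)Y_i)$, and let $t$ act by $u\mapsto u+1$. Since $t^*Y_i=\lb Y_i$,
\[
t^{-1}\exp(\ell(m)Y_i)\,t=\exp(\lb\ell(m)Y_i)=\exp(\ell(Bm)Y_i).
\]
So the relations \eqref{gamma} hold, and $\G$ acts on $T_+$. An element $w\in\Lb$ preserves
each interval $[k,k+1]$, and acts on it as $\phi^k(w)$ acts on $[0,1]$.

Let $T_-$ be a second copy of $\Rb$, with coordinate also called $u$. On $T_-$ we let $\Lb$
act trivially and $t$ act by $u\mapsto u+1$. Form the line
\[
T=T_-\sqcup\{0\}\sqcup T_+
\]
by attaching a new point $0$ at the end $u=-\infty$ of $T_-$ and at the end $u=+\infty$ of
$T_+$, with $s=1/u$ as a local coordinate. Extend $s$ to a global coordinate $T\to\Rb$, so
that $T_\pm=\{\pm s>0\}$. We let $\G$ fix the point $0$.

\begin{prop}\label{action}
The action of $\G$ on $T$ is of class $C^\infty$. The germ of $\g\in\G$ at $s\in T$ is
trivial if and only if
\[
\g=1\quad\text{when }s\ge0,\qquad\qquad\g\in\Lb\quad\text{when }s<0 .
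\]
Every orbit meets every neighbourhood of $0$.
\end{prop}

\begin{proof}
Near $0$ we have $t(s)=s/(1+s)$, which is smooth. The coefficient of $Y_i$ and all its
$u$-derivatives are $O(\lb^u)$ as $u\to+\infty$. Since $\partial_s=-u^2\partial_u$, the
field $Y_i$, extended by zero to $s\le0$, is smooth and vanishes to infinite order at $0$.
Hence its flow is smooth on $T$.

An element $wt^k$ with $w\in\Lb$ and $k\ne0$ maps each interval $[j,j+1]$ of $T_\pm$
increasingly onto $[j+k,j+k+1]$. It therefore has no fixed point other than $0$, and its
germs are nontrivial. A nontrivial $w\in\Lb$ is the identity on $T_-$. By Lemma
\ref{generic}, applied to the elements $\phi^k(w)$, it is not the identity on any open
subinterval of $T_+$. So its germ at every $s\geq0$ is nontrivial. The last assertion is
already true for the powers of $t$.
\end{proof}

Denote by $\cg$ the groupoid of germs of this action. It is an \'etale groupoid with unit
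space $T$. It is not Hausdorff, since the germs at $0$ of two elements of $\Lb$ cannot be
separated.

\section{Realization by a Foliation}\label{foliation}

Our aim here is a foliation of $M$ whose holonomy groupoid is equivalent to $\cg$. We
realize $\phi^{-1}$ by a diffeomorphism of a ball in \ref{ball}, and use it in
\ref{pieces} to cut $M$ into three pieces. The pieces are foliated in \ref{glue}, and the
holonomy is determined in \ref{holonomy}.

\subsection{}\label{ball}
We use only general position, the isotopy extension theorem, and the uniqueness of tubular
neighbourhoods and collars, for which see \cite{hi76}.

\begin{lemma}\label{handle}
Let $p\ge6$. There are a compact connected submanifold $W\subset\Rb^p$ of codimension zero
and a diffeomorphism $h_0$ of $\Rb^p$ with the following properties.
\begin{itemize}
\item $W$ is a regular neighbourhood of a $2$-complex, $N=\partial W$ is connected, and
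$\pi_1(N)=\pi_1(W)=\Lb$.
\item $h_0$ is joined to the identity by a compactly supported isotopy.
\item $h_0$ preserves $W$ and induces $\phi^{-1}$ on $\pi_1(W)$. On a two-sided collar
$N\times[-1,1]$ it has the form $h_0|_N\times\id$.
\end{itemize}
\end{lemma}

\begin{proof}
Embed two disjoint copies of the torus $\Rb^2/\Zb^2$ in $\Rb^p$. Let $W$ be the union of
closed tubular neighbourhoods of the tori and of a $1$-handle, whose core joins the
fibres over the two origins. Then $\pi_1(W)=A_1*A_2$. Since $W$ has handles of index at
most $2$, it is obtained from a collar of $N$ by attaching handles of index at least
$p-2\ge3$. This gives the first item.

For $p\ge6$ any two embeddings of a closed surface in $\Rb^p$ are isotopic. So there is a
compactly supported isotopy from the identity to a diffeomorphism $h_0$ which restricts to
$B^{-1}$ on each torus. After a further isotopy $h_0$ is an isometric bundle map on the
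two tubular neighbourhoods. It preserves the orientations of $\Rb^p$ and of the tori, so
we can also assume that it is the identity on the fibres over the origins.

The exterior of the two neighbourhoods is simply connected and has dimension at least
$4$. Hence the core of the $1$-handle and its image under $h_0$ are isotopic in the
exterior, relative to their ends. We can thus arrange that $h_0$ fixes the core and
preserves the handle, and finally that it is a product on a collar of $N$. With a base
point on the core, $h_0$ acts on $\pi_1(W)$ as $B^{-1}$ on each free factor.
\end{proof}

\subsection{}\label{pieces}
For a diffeomorphism $h$ of a manifold $Z$, we write the mapping torus as the quotient of
$Z\times\Rb$ by $(z,\theta)\mapsto(hz,\theta+1)$.

Let $M$ be as in Theorem \ref{mainthm}. It is the mapping torus of an
orientation-preserving diffeomorphism $h_1$ of a closed connected manifold $Z$ of
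dimension $p\ge6$. After an isotopy $h_1$ is the identity on an open ball, which we
identify with $\Rb^p$. Put $h=h_1h_0$. As $h$ is isotopic to $h_1$, its mapping torus is
again $M$. We have an $h$-invariant decomposition
\[
Z=W_-\cup(N\times[-1,1])\cup W_+ ,
\]
where $W_+$ is a slightly smaller copy of $W$. The manifold $W_-$ is connected, and
$\pi_1(W_-)=\pi_1(Z)$ by general position. Correspondingly
\begin{equation}\label{three}
M=M_-\cup(L\times[-1,1])\cup M_+ ,
\end{equation}
where $M_\pm$ and $L$ are the mapping tori of $h$ on $W_\pm$ and on $N$.

Let $\widetilde W$ be the universal covering of $W_+$. Its boundary is the universal
covering $\widetilde N$ of $N$. Since $h$ induces $\phi^{-1}$, it has a lift
$\widetilde h$ with $\widetilde h\,w\,\widetilde h^{-1}=\phi^{-1}(w)$ for all deck
transformations $w\in\Lb$. Letting $t$ act by $\widetilde h$, we get an action of $\G$ on
$\widetilde W$. Let $\G$ act on the line $\Rb_\theta$ with coordinate $\theta$ by
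$t\theta=\theta+1$, with $\Lb$ acting trivially. The diagonal actions of $\G$ on the two
products below are free and proper, and
\begin{equation}\label{quot}
M_+=(\widetilde W\times\Rb_\theta)/\G,\qquad
L=(\widetilde N\times\Rb_\theta)/\G .
\end{equation}

The next lemma allows us to replace $\Rb_\theta$ by $T_+$ in the first of these formulas.

\begin{lemma}\label{theta}
There is a smooth function $\vt:\widetilde W\times T_+\to\Rb$ such that
$(z,u)\mapsto(z,\vt(z,u))$ is a $\G$-equivariant diffeomorphism
$\widetilde W\times T_+\to\widetilde W\times\Rb_\theta$, and $\partial_u\vt>0$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(\widetilde W)$ with $\chi\ge0$ and
$\sum_{w\in\Lb}\chi(wz)=1$. For $u\in[0,1]$ set
\[
\vt(z,u)=\sum_{w\in\Lb}\chi(wz)\,w(u).
\]
The sum is locally finite and $\Lb$-invariant. For each $z$ the function $\vt(z,\cdot)$ is a
convex combination of elements of $\cd$, and hence belongs to $\cd$. For $u\in[k,k+1]$ set
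\[
\vt(z,u)=\vt(\widetilde h^{-k}z,u-k)+k .
\]
The difference $\vt-u$ vanishes to infinite order at the integers from both sides, so
$\vt$ is smooth. Each $\vt(z,\cdot)$ is an increasing diffeomorphism of the line. By
construction $\vt\circ t=\vt+1$. Since $\Lb$ is normal in $\G$, the $\Lb$-invariance on
$[0,1]$ implies $\Lb$-invariance on each $[k,k+1]$.
\end{proof}

\subsection{}\label{glue}
We now foliate the three pieces in \eqref{three}.

Write $M_-=(W_-\times T_-)/\langle t\rangle$, identifying $\theta$ with $u$. We foliate it by
the images of $W_-\times\{u\}$, that is, by the fibres of the mapping torus.

By Lemma \ref{theta} and \eqref{quot} we have $M_+=(\widetilde W\times T_+)/\G$. We foliate
it by the images of $\widetilde W\times\{u\}$.

For the middle piece, let $\G$ act diagonally on $\widetilde N\times\Rb_\theta\times T$. For
$(z,\theta)\in\widetilde N\times\Rb_\theta$ define
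\[
I(z,\theta)=\{u\in T_-\mid u\le\theta\}\ \cup\ \{0\}\ \cup\
\{u\in T_+\mid\vt(z,u)\ge\theta\}.
\]
This is a compact interval of $T$ containing $0$ in its interior, and its endpoints depend
smoothly on $(z,\theta)$. The set
\[
C=\{(z,\theta,s)\mid s\in I(z,\theta)\}
\]
is $\G$-invariant. Thus $C/\G$ is an oriented bundle of compact intervals over $L$, and we
can identify it with $L\times[-1,1]$. We foliate it by the images of the level sets of $s$.
The level $s=0$ gives a compact leaf, which is a copy of $L$.

In all three pieces the leaves are transverse to the boundary. For $C/\G$ this holds because
$\partial_\theta$ is tangent to the leaves and transverse to $\partial C$. The two boundary
components of $C$ are
\[
\{(z,u,u)\mid z\in\widetilde N,\ u\in T_-\}\quad\text{and}\quad
\{(z,\vt(z,u),u)\mid z\in\widetilde N,\ u\in T_+\}.
\]
The projection to $\widetilde N\times\Rb_\theta$ identifies the quotient of each of them with
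$L$. Under this identification the induced foliations are exactly those induced on
$\partial M_-=L$ and on $\partial M_+=L$. Choose collars by means of vector fields tangent to
the leaves. In these collars the foliations are products, so they fit together to a
$C^\infty$ foliation $\cf$ of the manifold \eqref{three}. It is transversally oriented by
the coordinate $s$ of $T$.

\subsection{}\label{holonomy}
Fix a point $(z_0,\theta_0)$ of $\widetilde N\times\Rb_\theta$. Let $I$ be an open interval with
$0\in I\subset I(z_0,\theta_0)$, whose endpoint in $T_+$ has an integer coordinate $u$. Then $I$
is $\Lb$-invariant. We regard it as a transversal to $\cf$, lying in one fibre of
$C/\G\to L$.

\begin{prop}\label{groupoid}
The transversal $I$ meets every leaf, and the restriction of the holonomy groupoid to $I$ is
$\cg|_I$. If $Z$ is simply connected, the holonomy covering of every leaf is simply connected.
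\end{prop}

\begin{proof}
The compact leaf $L$ separates $M$. Let $M^{\geq}$ be the closed saturated set consisting of
$L$ and the side containing $M_+$. It is the quotient, by a free and proper action of $\G$, of
\[
(\widetilde W\times T_+)\cup(C\cap\{s\ge0\}).
\]
On this space $s$ is an equivariant submersion onto $\{0\}\cup T_+$, and its level sets cover
the leaves. The level set over $0$ is $\widetilde N\times\Rb$. The level set over $u\in T_+$ is
$\widetilde W$ with the infinite collar $\{(z,\theta)\mid\theta\le\vt(z,u)\}$ attached. All
these level sets are connected and simply connected.

It follows that the leaves in $M^{\geq}$ correspond to the orbits of $\G$ in
$\{0\}\cup T_+$. It also follows that, for $s,s'\in I\cap\{s\ge0\}$, the homotopy classes of
leafwise paths from $s$ to $s'$ correspond to the elements $\g\in\G$ with $\g s=s'$. The
holonomy of such a path is the germ of $\g$ at $s$. For $s=0$ this is true on both sides of $0$,
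because a neighbourhood of $L$ is the suspension of the action of $\G$ on $T$. By Proposition
\ref{action} different elements $\g$ have different germs at $s$. So the holonomy coverings of
the leaves in $M^{\geq}$ are simply connected.

The complement of $M^{\geq}$ is the quotient by $\langle t\rangle$ of
\[
(W_-\times T_-)\cup\{(z,\theta,u)\in N\times\Rb\times T_-\mid\theta\ge u\}.
\]
Here the level sets of $u$ are copies of $W_-$ with an infinite collar, and they project
diffeomorphically onto the leaves. Two points of $I\cap T_-$ lie on the same leaf exactly when
they differ by a power $t^k$, and the holonomy of any leafwise path between them is then the
germ of $t^k$. These are all the germs of elements of $\G$ there, since $\Lb$ acts trivially on
$T_-$. If $Z$ is simply connected, so are these leaves.

Finally $I$ meets every leaf because it meets every orbit of $\G$ in $T$.
\end{proof}

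\section{Computation of the Foliation Algebra}\label{algebra}

We recall the reduced norm in \ref{norm}, and prove in \ref{split} that the algebra of $\cg$ is a
direct sum. Theorem \ref{mainthm} is deduced in \ref{proof1}, and Theorem \ref{local} in
\ref{proof2}.

\subsection{}\label{norm}
Let $\mathcal H$ be an \'etale groupoid with Hausdorff unit space. The convolution algebra
$C_c(\mathcal H)$ is spanned by the continuous compactly supported functions on open
bisections, extended by zero. For each unit $s$ it acts on $\ell^2(\mathcal H_s)$, where
$\mathcal H_s$ is the set of arrows with source $s$. The algebra $C^*_r(\mathcal H)$ is the
completion of $C_c(\mathcal H)$ for the supremum of the norms in these representations
\cite{cn82, ks02}.

Restricting to a transversal which meets every orbit does not change the Morita class of the
reduced algebra, also when the groupoid is not Hausdorff \cite{hs83, tu04}. By Propositions
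\ref{action} and \ref{groupoid}, therefore,
\begin{equation}\label{morita}
K_*\left(C^*_r(M,\cf)\right)\cong K_*\left(C^*_r(\cg|_I)\right)\cong
K_*\left(C^*_r(\cg)\right).
\end{equation}

\subsection{}\label{split}
Write $\overline T_\pm=T_\pm\cup\{0\}$. These are closed half-lines. Consider the crossed
products
\[
\mathcal A_-=C_0(\overline T_-)\rtimes_r\Zb,\qquad
\mathcal A_+=C_0(\overline T_+)\rtimes_r\G ,
\]
where $\Zb=\G/\Lb$.

\begin{prop}\label{sum}
$C^*_r(\cg)\cong\mathcal A_-\oplus\mathcal A_+$.
\end{prop}

\begin{proof}
Let $\mathcal R$ be the algebraic crossed product of $C_c(T)$ by $\G$. The germs of a fixed
$\g\in\G$ form an open bisection of $\cg$, and these bisections cover $\cg$. A partition of
unity shows that the natural homomorphism $\mathcal R\to C_c(\cg)$ is onto. Restriction of
functions, combined for the minus sign with $\G\to\Zb$, gives homomorphisms
$\pi_\pm:\mathcal R\to\mathcal A_\pm$ with dense images.

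For $s\ge0$ we have $\cg_s=\G$ by Proposition \ref{action}. The representation of $\mathcal R$
on $\ell^2(\cg_s)$ is $\pi_+$ followed by the regular representation of $\mathcal A_+$ induced
from evaluation at $s$. These regular representations are jointly faithful on $\mathcal A_+$.

For $s<0$ we have $\cg_s=\Zb$, and the representation on $\ell^2(\cg_s)$ is obtained in the
same way from $\pi_-$. The evaluations at the points $s<0$ are jointly faithful on
$C_0(\overline T_-)$, because $T_-$ is dense in $\overline T_-$. So the induced representations
are jointly faithful on $\mathcal A_-$.

Hence the reduced norm of $x\in\mathcal R$ is $\max(\|\pi_-(x)\|,\|\pi_+(x)\|)$. In other words
$C^*_r(\cg)$ is the closure of $(\pi_-,\pi_+)(\mathcal R)$ in
$\mathcal A_-\oplus\mathcal A_+$.

Choose nontrivial elements $a\in A_1$ and $b\in A_2$. They generate a free group. Put
\begin{equation}\label{markov}
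H=\tfrac14\left(a+a^{-1}+b+b^{-1}\right)\in\Cb[\Lb].
\end{equation}
By Kesten's theorem \cite{ke59}, $H$ has norm $\sqrt3/2$ in every multiple of the regular
representation of this free group. For $x\in\mathcal R$ the element $H^nx$ lies in
$\mathcal R$, and
\[
\pi_-(H^nx)=\pi_-(x),\qquad
\|\pi_+(H^nx)\|\le(\sqrt3/2)^n\,\|\pi_+(x)\| .
\]
Letting $n\to\infty$, we see that the closure contains $(\pi_-(x),0)$. It then contains
$(0,\pi_+(x))$ too, and so it is the whole direct sum.
\end{proof}

\subsection{}\label{proof1}
We use two exact sequences, each valid for an arbitrary action on a $C^*$-algebra $E$. The
Pimsner--Voiculescu sequence \cite{pv80} is a six-term sequence relating $K_*(E)$, $K_*(E)$ and
$K_*(E\rtimes\Zb)$. Pimsner's sequence \cite{pi86}, applied to the tree of the free product
$\Lb=A_1*A_2$, is the six-term sequence
\[
\cdots\to K_*(E)\to K_*(E\rtimes A_1)\oplus K_*(E\rtimes A_2)\to
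K_*(E\rtimes_r\Lb)\to K_{*-1}(E)\to\cdots .
\]

\begin{proof}[Proof of Theorem \ref{mainthm}]
The algebras $C_0(\overline T_\pm)\cong C_0([0,\infty))$ are contractible, so their $K$-theory is
zero. By the Pimsner--Voiculescu sequence $K_*(\mathcal A_-)=0$.

Let $E=C_0(\overline T_+)$. Two applications of the same sequence give $K_*(E\rtimes A_i)=0$ for
$i=1,2$. Pimsner's sequence then gives $K_*(E\rtimes_r\Lb)=0$. Since
$\mathcal A_+=(E\rtimes_r\Lb)\rtimes\Zb$, we conclude that $K_*(\mathcal A_+)=0$.

Proposition \ref{sum} and \eqref{morita} now show that $K_*(C^*_r(M,\cf))=0$. The statement about
the monodromy groupoid is the last part of Proposition \ref{groupoid}.
\end{proof}

\subsection{}\label{proof2}
In codimension one the class $\beta$ is described as follows. For a positively oriented open
transverse arc $J$, the inclusion of $C_0(J)$ in $C^*_r(G|_J)$ gives a map
$K_1(C_0(J))\to K_1(C^*_r(M,\cf))$, and $\beta$ is the image of the positive generator. This image
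does not change when $J$ is replaced by a subarc or is moved by holonomy. As $M$ is connected, it is
independent of $J$.

\begin{proof}[Proof of Theorem \ref{local}]
A transversally oriented codimension one foliation of a closed manifold has a closed transversal.
Since the manifold is orientable, this transversal has a neighbourhood $S^1\times\Rb^p$, $p\geq6$, in
which $\cf_0$ is the foliation by the fibres $\Rb^p$.

Apply the construction of Section \ref{foliation} with $Z=\Rb^p$ and $h=h_0$. The isotopy of Lemma
\ref{handle} identifies the mapping torus of $h_0$ with $S^1\times\Rb^p$, by a fibre-preserving map
which is the identity outside a compact set. On $M_-$ the new foliation is the foliation by fibres.
So it extends, by $\cf_0$, to a foliation $\cf$ of the whole manifold. Let $G$ be its holonomy
groupoid.

The compact set $M^{\geq}$ is still saturated. Consequently the arrows of $G|_I$ with source
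$s\ge0$ are as in Proposition \ref{groupoid}. They form a subset of $\G$ on which $\Lb$ acts freely
by left multiplication. The arrows with source $s<0$ have their range in $I\cap T_-$, where all
germs of $\Lb$ are trivial.

The group $\Lb$ acts on $I$ by holonomy transformations, so the element $H$ of \eqref{markov} is a
multiplier of $C^*_r(G|_I)$. It has norm at most $\sqrt3/2$ in the regular representations at the
points $s\ge0$, and it is the identity in those at the points $s<0$. Hence for $f\in C_0(I)$ the limit
\[
j(f)=\lim_{n\to\infty}H^nf
\]
exists in $C^*_r(G|_I)$. It is zero in the first family of representations and agrees with $f$ in
the second. Thus $j$ is a $*$-homomorphism, and $j(f)$ depends only on the restriction of $f$ to the
half-open interval $I\cap\overline T_-$. If $f$ vanishes outside $J=I\cap T_-$, then $j(f)=f$.

The inclusion $C_0(J)\to C^*_r(G|_I)$ therefore factors through the contractible algebra
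$C_0(I\cap\overline T_-)$. It induces zero on $K$-theory, and $\beta=0$.
\end{proof}

\begin{rem}
One can see directly where the separation of the groupoid enters the construction of the
transverse fundamental class. That construction starts from the integral over the space of units,
which has to be a closed graded trace. For $f\in C_c^\infty(T)$ and $1\ne w\in\Lb$, the form
$d(fw)$ on $\cg$ restricts on the units to $df$ over $T_-$ and to zero elsewhere. Its integral is
$f(0)$, which need not vanish. So the trace is not closed. A boundary term of this kind also occurs for
the Reeb foliation, where the holonomy is amenable. Theorem \ref{mainthm} shows that in the presence of a
spectral gap no correction of the cocycle can restore the formula \eqref{formula}.
\end{rem}

\end{document}
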